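\documentclass{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\kk}{\mathbf k}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\sW}{\mathsf W}
\newcommand{\Ainftycat}{\mathcal{C}\!\operatorname{at}_{A_\infty}}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cone}{Cone}
\DeclareMathOperator{\Cyl}{Cyl}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\id}{id}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ac}{\mathrm{ac}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
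\newtheorem{construction}[theorem]{Construction}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{remark}[theorem]{Remark}

\title{Stable tame isomorphism and Whitehead torsion for dg algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine what is forgotten when a finite semifree dg algebra over a field, such as a Chekanov--Eliashberg algebra, is regarded as an object of the infinity-category of A-infinity-categories. A quasi-isomorphism of such algebras has a torsion in a relative $K_1$ of the enveloping algebra. We prove that it is homotopic to a stable tame isomorphism exactly when this torsion vanishes, with no restriction on degrees. We also prove that every isomorphism has zero torsion, so that stably isomorphic algebras are stably tame isomorphic. As an application, we find two Legendrian spheres in $\RR^5$ whose rational Chekanov--Eliashberg algebras are quasi-isomorphic but not stably tame isomorphic.
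\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $\kk$ is a field, and gradings are cohomological and by $\ZZ$. A {\em presentation} is a unital dg algebra $A$ together with a finite set of homogeneous {\em generators}. They must generate $A$ freely as a graded algebra, and they must admit an order in which the differential of each is a polynomial in the preceding ones. Such an order is called {\em admissible}. Generators may have degrees of both signs. The guiding example is the Chekanov--Eliashberg algebra of a closed Legendrian in $\RR^{2n+1}$ with zero Maslov class, whose generators are the Reeb chords ordered by length~\cite{chekanov,ees}. There are two standard ways to say that two presentations are the same.

The first is that they are quasi-isomorphic. By the comparison theorems of Pascaleff, Canonaco--Ornaghi--Stellari and Tanaka~\cite{pascaleff,cos,tanaka}, this means that they are equivalent, as categories with one object, in the $\infty$-category $\Ainftycat$ of $A_\infty$-categories.

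The second is due to Chekanov. A {\em stabilization} of $A$ is obtained by adjoining finitely many pairs of generators $p,q$ with $dq=p$. A {\em stable isomorphism} from $A$ to $B$ is a composite of dg algebra maps
\[
A\hookrightarrow A'\xrightarrow{\ \cong\ }B'\to B,
\]
where $A'$ and $B'$ are stabilizations and the last map kills the added generators. It is {\em tame} if the middle map, as a map of graded algebras, is a composite of a bijection of generators and of automorphisms $x\mapsto ux+v$. Here $u\in\kk^\times$, $v$ is a polynomial in the generators other than $x$, and those generators are fixed. Legendrian isotopy preserves the Chekanov--Eliashberg algebra up to stable tame isomorphism.

We will also use a more restrictive notion. A {\em substitution} replaces one generator $x$ by $ux+v$, where $v$ involves only generators that precede $x$ in some admissible order. We view the identity of $A$ as a map from the old presentation to the new one. Substitutions, inclusions into stabilizations, and relabelings of generators are called {\em moves}. A quasi-isomorphism is {\em simple} if, in the homotopy category of dg algebras, it is a composite of moves and their inverses.

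A stable tame isomorphism is a quasi-isomorphism. How much finer the one relation is than the other is a long-standing question in Legendrian contact homology; see~\cite{etnyre-ng} for background. One difference is easy to see. The Euler characteristic $\sum_x(-1)^{|x|}$ of the set of generators is a stable invariant, and an acyclic presentation can have any Euler characteristic. We give a complete description of the difference.

\subsection{Main results}

Write $A^e=A\otimes A^{\op}$. In Section~\ref{section. torsion} we attach to a presentation $A$ an abelian group $\Wh(A)$, which is invariant under quasi-isomorphism and lies in an exact sequence
\begin{equation}\label{eqn. Wh sequence}
\kk^\times\to K_1(A^e)\to\Wh(A)\to\ZZ\to K_0(A^e).
\end{equation}
The last map sends $1$ to the free module. A quasi-isomorphism $f:A\to B$ of presentations has a {\em torsion} $\tau(f)\in\Wh(B)$, which is the torsion of its noncommutative Jacobian matrix.

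\begin{theorem}\label{theorem. main}
For a quasi-isomorphism $f:A\to B$ of presentations, the following are equivalent:
\begin{enumerate}[(a)]
\item $\tau(f)=0$;
\item $f$ is simple;
\item $f$ is homotopic to a stable tame isomorphism;
\item $f$ is homotopic to a stable isomorphism.
\end{enumerate}
\end{theorem}

Free algebras have automorphisms that are not tame~\cite{umirbaev}. Nevertheless, tameness can be dropped from Chekanov's definition:

\begin{corollary}\label{cor. tame}
Stably isomorphic presentations are stably tame isomorphic.
\end{corollary}

Our second result lists the presentations of a given quasi-isomorphism type. Let $\Aut(A)$ be the automorphism group of $A$ in the homotopy category of dg algebras. It acts on $\Wh(A)$ by the affine transformations $\alpha\cdot w=\tau(\alpha)+\alpha_*w$.

\begin{theorem}\label{theorem. classification}
Let $A$ be a presentation. Sending a quasi-isomorphism $f:B\to A$ to $\tau(f)$ induces a bijection
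\[
\frac{\{\text{presentations equivalent to $A$ in $\Ainftycat$}\}}{\text{stable tame isomorphism}}
\ \cong\ \Wh(A)/\Aut(A).
\]
\end{theorem}

\begin{remark}[Earlier work]
The model for these statements is Whitehead's simple homotopy theory~\cite{cohen,milnor}. Baues~\cite{baues} developed an axiomatic version that applies to chain algebras with generators in degrees of one sign. Efimov~\cite{efimov} showed that a class in a quotient of $K_0(A^e)$ is the obstruction to the {\em existence} of a finite presentation of a dg-category, up to Morita equivalence. Our theorems concern uniqueness, one degree higher in $K$-theory. Torsions with coefficients coming from a fundamental group have been used in symplectic topology, for example in~\cite{abouzaid-kragh,ag-igusa}. The torsion here is intrinsic to the algebra, and can distinguish spheres.
\end{remark}

\begin{remark}[The proofs]
The classical proof that (a) implies (b) trades cells upward until attaching maps become linear for degree reasons. This cannot work when generators have degrees of both signs. We use instead the familiar fact that the suspension of an augmented associative algebra is free, together with the geometric view of the Whitehead group explained in~\cite{cohen}.

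That (d) implies (a) is an analogue of Chapman's theorem on the topological invariance of torsion~\cite{chapman}. It is not enough to factor the Jacobian into elementary matrices, because the intermediate bases need not have admissible orders. Our argument adapts the methods of Quillen, Gersten and Waldhausen for filtered and free rings~\cite{quillen,gersten,waldhausen-free}.
\end{remark}

\subsection{Five equivalence relations}

For two presentations we now have the following implications:
\[
\begin{array}{ccccc}
\text{related by moves}&\Longleftrightarrow&\text{stably tame isomorphic}&\Longleftrightarrow&\text{stably isomorphic}\\
&&\Downarrow&&\\
&&\text{quasi-isomorphic}&\Longleftrightarrow&\text{equivalent in }\Ainftycat.
\end{array}
\]
The top row is Theorem~\ref{theorem. main}. For the bottom row, recall from~\cite{tanaka} that the localizations of dg-categories and of unital $A_\infty$-categories along quasi-equivalences agree. A presentation is a cofibrant dg-category, so an equivalence from it to another presentation is represented by a map of dg algebras. Theorem~\ref{theorem. classification} measures the failure of the vertical arrow to be reversible.

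\subsection{Applications}

The following corollaries are proved in Section~\ref{section. corollaries}.

\subsubsection{When little or nothing is lost}

\begin{corollary}\label{cor. nothing lost}
\begin{enumerate}[(a)]
\item If $H^0(A)=\kk$ and $H^i(A)=0$ for $i>0$, then every presentation quasi-isomorphic to $A$ is stably tame isomorphic to $A$.
\item Acyclic presentations are classified up to stable tame isomorphism by their Euler characteristic.
\end{enumerate}
\end{corollary}

To our recollection the acyclic case has been treated by Dimitroglou Rizell, and we claim no novelty for it.

\subsubsection{The presentations of the Laurent polynomials}

For $m,n\in\ZZ$, let $A_{m,n}$ have generators $t,s$ of degree $0$, generators $a,b,p$ of degree $-1$, and generators $c,q$ of degree $-2$. The nonzero differentials are
\[
da=ts-1,\qquad db=st-1,\qquad dc=at-tb,\qquad dq=t^m\,p\,t^n,
\]
where negative powers of $t$ stand for powers of $s$.

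\begin{corollary}\label{cor. laurent}
Each $A_{m,n}$ is quasi-isomorphic to $\kk[t^{\pm1}]$, and every presentation quasi-isomorphic to $\kk[t^{\pm1}]$ is stably tame isomorphic to some $A_{m,n}$. The only stable isomorphisms between distinct members of this family are between $A_{m,n}$ and $A_{-m-1,-n-1}$, and these two are stably tame isomorphic.
\end{corollary}

So over every field, one quasi-isomorphism type can contain infinitely many stable tame types with the same number of generators in each degree.

\subsubsection{Legendrian spheres}

The extra information is visible in contact topology.

\begin{corollary}\label{cor. legendrian}
There are two Legendrian $2$-spheres in the standard contact $\RR^5$ whose Chekanov--Eliashberg algebras over $\QQ$ are quasi-isomorphic but not stably isomorphic.
\end{corollary}

This is the only result that uses Floer theory. The input, which includes the Legendrian surgery formula with integer coefficients, is stated in Recollection~\ref{recollection. spheres}. We do not know whether there are such pairs over $\ZZ$, or among knots in $\RR^3$.

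\section{Torsion}\label{section. torsion}

\subsection{A fact about homotopic attaching maps}

\begin{recollection}
Dg algebras form a model category whose weak equivalences are the quasi-isomorphisms and whose fibrations are the surjections~\cite{hinich}. An {\em extension} $A\subset B$ is an inclusion of presentations for which the generators of $A$ are among those of $B$. The remaining generators are called {\em new}, and we always order them last. Extensions are cofibrations, and presentations are cofibrant.

Given maps $f,g:A\to B$, an {\em $(f,g)$-derivation} is a linear map $h$ of degree $-1$ with
\[
h(ab)=h(a)g(b)+(-1)^{|a|}f(a)h(b).
\]
Its values on the generators of $A$ can be prescribed freely. It is a {\em homotopy} if $f-g=dh+hd$, which can be checked on generators. Homotopies are the maps to the path object $B\otimes C^*(\Delta^1)$. Hence homotopy classes of maps out of a presentation are the morphisms of the homotopy category.
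\end{recollection}

\begin{notation}
For an extension $A\subset B$ and a map $f:A\to A'$ of presentations, $f_*B$ denotes the pushout. It is an extension of $A'$ with the same new generators. For extensions $B,B'$ of $A$, we write $B\sim_AB'$ if they are related by moves and inverse moves on the new generators. This relation is preserved by pushouts. If $B\sim_AA$, then the inclusion $A\subset B$ is simple.
\end{notation}

\begin{lemma}\label{lemma. homotopic attaching}
Let $A\subset B$ be an extension and let $f,g:A\to A'$ be homotopic. Then $f_*B\sim_{A'}g_*B$.
\end{lemma}

\begin{proof}
Let $h$ be a homotopy, and let $\tilde f:B\to f_*B$ be the canonical map. We extend $g$ and $h$ to a map $\tilde g:B\to f_*B$ and a homotopy $\tilde h$ from $\tilde f$ to $\tilde g$, one new generator $y$ at a time, by setting
\[
\tilde g(y)=y-\tilde h(dy),\qquad \tilde h(y)=0.
\]
By induction, $d\tilde g(y)=\tilde f(dy)-d\tilde h(dy)=\tilde g(dy)$. The homotopy equation holds on $y$ by construction. The element $\tilde h(dy)$ involves only generators preceding $y$. So the $\tilde g(y)$ arise from the $y$ by substitutions, and with these generators $f_*B$ is $g_*B$.
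\end{proof}

\begin{construction}[Mapping cylinders]\label{construction. cylinder}
Let $f:A\to B$ be a map of presentations. Form $\Cyl(f)$ from the free product of $A$ and $B$ by adding a generator $\bar x$ for each generator $x$ of $A$. Write $i$ and $j$ for the inclusions of $A$ and $B$. Let $h$ be the $(i,jf)$-derivation with $h(x)=\bar x$, and put
\[
d\bar x=x-f(x)-h(dx).
\]
By induction $d^2=0$ and $h$ is a homotopy from $i$ to $jf$. Order the generators as those of $B$ followed by $x_1,\bar x_1,x_2,\bar x_2,\dots$. Replacing each $x$ by $d\bar x$ is then a sequence of substitutions, and it turns $\Cyl(f)$ into a stabilization of $B$. So $j$ is a composite of moves and inverse substitutions.

When $f=\id_A$, the same holds for $i$. A homotopy between two maps out of $A$ is the same thing as a map out of $\Cyl(\id_A)$ that restricts to them along $i$ and $j$.
\end{construction}

\subsection{Based modules}

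Let $R$ be a dg algebra with $1\ne0$; it may be acyclic. A {\em based module} is a dg $R$-module with a finite homogeneous basis that has an admissible order. This means that the differential of each basis element lies in the span of the preceding ones. A {\em based submodule} is a dg submodule spanned by part of the basis. Based modules are cofibrant, so the acyclic ones are contractible.

The moves have linear versions. A substitution replaces a basis element $e$ by $ue+v$, with $u\in\kk^\times$ and $v$ in the span of the elements preceding $e$ in some admissible order. A stabilization adds basis elements $p,q$ with $dq=p$.

\begin{defn}
$\sW(R)$ is the set of acyclic based modules modulo moves. It is a commutative monoid under direct sum, and is functorial in $R$ by base change. The {\em torsion} of a quasi-isomorphism $\phi$ of based modules is $\tau(\phi)=[\cone(\phi)]$.
\end{defn}

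The usual rules of torsion hold in this setting. We give the proofs, since our substitutions are restricted.

\begin{lemma}\label{lemma. rules}
\begin{enumerate}[(a)]
\item If $M'\subset M$ is a based submodule and $M'$ and $M/M'$ are acyclic, then $[M]=[M']+[M/M']$.
\item Identity maps have torsion zero. $\sW(R)$ is a group, and $[M[1]]=-[M]$.
\item $\tau(\phi)$ depends only on the homotopy class of $\phi$, and $\tau(\psi\phi)=\tau(\psi)+\tau(\phi)$.
\item Suppose $\phi:M\to N$ carries a based submodule $M'$ into a based submodule $N'$, and induces quasi-isomorphisms $\phi'$ on submodules and $\phi''$ on quotients. Then $\tau(\phi)=\tau(\phi')+\tau(\phi'')$.
\item The inclusion of a based submodule $M'\subset M$ with acyclic quotient has torsion $[M/M']$. The identity map between two bases that differ by a substitution has torsion zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The bases give a graded splitting of $M\to M/M'$. Since $M'$ is contractible, this splitting can be corrected to a chain map by adding a map into $M'$. The correction is a sequence of substitutions.

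(b) Filter $\cone(\id_M)$ by the initial segments of an admissible order on $M$. Each subquotient is a stabilization of zero, so (a) gives the first claim. For acyclic $M$, apply (a) to $M\subset\cone(\id_M)$.

(c) A homotopy changes the cone by substitutions. Given $\phi:M\to N$ and $\psi:N\to L$, consider the cone of
\[
M\oplus N\to N\oplus L,\qquad (m,n)\mapsto(\phi m-n,\psi n).
\]
It has the based submodule $\cone(\phi)$, with quotient $\cone(\psi)$. After substituting $(m,\phi m)$ for each basis element $m$, it has the based submodule $\cone(\psi\phi)$, with quotient $\cone(-\id_N)$. Now use (a) and (b).

(d) Apply (a) to the cones.

(e) The cone of the inclusion contains $\cone(\id_{M'})$, with quotient $M/M'$. For the second claim, a substitution in the target turns the cone into the cone of an identity of based modules.
\end{proof}

For an ordinary nonzero commutative $\kk$-algebra $R$, every basis has an admissible order, by degree. In this case $\sW(R)$ is the classical group $K_1(R)/\kk^\times$ of torsions of based acyclic complexes~\cite{cohen}. In particular $\sW(\kk)=0$.

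\begin{prop}\label{prop. K theory}
There is an exact sequence
\[
\kk^\times\to K_1(R)\to\sW(R)\to\ZZ\to K_0(R),
\]
natural in $R$, in which $\sW(R)\to\ZZ$ is the Euler characteristic of the basis. Hence quasi-isomorphisms of dg algebras induce isomorphisms on $\sW$.
\end{prop}

\begin{proof}
Consider based modules with an integer {\em level} assigned to each basis element. Call an $R$-linear map {\em filtered} if the coefficient of $e'$ in the image of $e$ is zero when $e'$ has higher level than $e$, and is a scalar when the levels agree. Let $\cT$ be the pretriangulated dg-category of such modules whose differential obeys the same condition, with the filtered maps as morphisms. Let $e_n$ be the free module of rank one in level $n$. The $e_n$ form a full exceptional collection indexed by $\ZZ$, so $K_i(\cT)=\bigoplus_\ZZ K_i(\kk)$ by additivity.

Let $\cT^{\ac}\subset\cT$ consist of the objects that are acyclic as $R$-modules. Write $M(j)$ for $M$ with all levels raised by $j\ge0$. The identity $M(j)\to M$ is filtered and has its cone in $\cT^{\ac}$. For fixed $M$ and $N$ and large $j$, every $R$-linear map $M(j)\to N$ is filtered. So $\operatorname{colim}_j\hom_{\cT}(M(j),N)=\hom_R(M,N)$. This vanishes for acyclic $N$, and therefore computes morphisms in the Verdier quotient. Thus $\cT/\cT^{\ac}$ is the category of based modules, whose idempotent completion is the category of perfect modules. Waldhausen's fibration theorem~\cite{waldhausen-spaces} and cofinality give an exact sequence
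\[
K_1(\cT)\to K_1(R)\to K_0(\cT^{\ac})\to K_0(\cT)\to K_0(R).
\]
The classes of the cones $c_n=\cone(e_{n+1}\to e_n)$ of the identity map to a basis of the kernel of the sum map $K_0(\cT)\to\ZZ$. Let $G$ be the quotient of $K_0(\cT^{\ac})$ by these classes. We obtain the asserted sequence with $G$ in place of $\sW(R)$, and it remains to identify the two groups.

If $N$ is contractible in $\cT$, then its subquotient in each level is the base change of an acyclic complex over $\kk$. So $[N]=0$ in $\sW(R)$ by Lemma~\ref{lemma. rules}(a). By the same lemma, forgetting levels now defines a homomorphism $G\to\sW(R)$.

Conversely, let $M$ and $M'$ be one acyclic based module with two assignments of levels. For large $j$ the identity $M(j)\to M'$ is filtered. An admissible order filters its cone, and the subquotients are shifts of cones of identity maps $e_m\to e_n$ with $m>n$. These vanish in $G$. So $[M(j)]=[M']$ in $G$, and likewise $[M(j)]=[M]$. The class in $G$ is therefore independent of the levels. If the levels increase strictly along an admissible order, then a substitution for that order is an isomorphism in $\cT$. A stabilization adds a shift of some $c_n$. This defines the inverse map $\sW(R)\to G$. The last claim follows from the five lemma.
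\end{proof}

\subsection{The torsion of a quasi-isomorphism}

For a presentation $A$, let $\Omega_A$ be the kernel of the multiplication $A\otimes A\to A$. It is a based $A^e$-module, with basis $\delta x=x\otimes1-1\otimes x$ indexed by the generators and with $d(\delta x)=\delta(dx)$. The based module
\[
D_A=\cone(\Omega_A\to A\otimes A)
\]
is a resolution of the bimodule $A$.

A map $f:A\to B$ induces a map $f_*\Omega_A\to\Omega_B$, where $f_*$ is base change along $A^e\to B^e$. If $f$ is a quasi-isomorphism, so is the map $f_*D_A\simeq B\otimes^{\mathbb L}_AB\to B\simeq D_B$. Hence so is $f_*\Omega_A\to\Omega_B$.

\begin{defn}
Put $\Wh(A)=\sW(A^e)$. For a quasi-isomorphism $f:A\to B$ of presentations, put
\[
\tau(f)=\tau(f_*\Omega_A\to\Omega_B)\in\Wh(B).
\]
\end{defn}

Proposition~\ref{prop. K theory} gives the sequence~\eqref{eqn. Wh sequence}.

\begin{lemma}\label{lemma. torsion of algebras}
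\begin{enumerate}[(a)]
\item $\tau(gf)=\tau(g)+g_*\tau(f)$.
\item If an extension $i:A\subset B$ is a quasi-isomorphism, then $\tau(i)=[\Omega_{B/A}]$, where $\Omega_{B/A}=\Omega_B/i_*\Omega_A$.
\item Homotopic quasi-isomorphisms have the same torsion and induce the same map on $\Wh$.
\item Simple maps have torsion zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from Lemma~\ref{lemma. rules}(c) and (e). A substitution $x\mapsto ux+v$ induces the linear substitution $\delta x\mapsto u\,\delta x+\delta v$. For a stabilization, $\Omega_{B/A}$ is a stabilization of zero. So moves have torsion zero, and by (a) so do the two inclusions $i,j:A\to\Cyl(\id_A)$.

Homotopic maps have the form $Hi$ and $Hj$, so by (a) both have torsion $\tau(H)$. The maps $i$ and $j$ have a common retraction, which is a quasi-isomorphism. Hence $i_*=j_*$ by Proposition~\ref{prop. K theory}. This proves (c), and (d) follows.
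\end{proof}

\subsection{Maps of torsion zero are simple}

For a based $A^e$-module $M$, the tensor algebra $T_A(M)$ is an extension of $A$ whose new generators are the basis of $M$. Moves on $M$ induce moves on these generators. If $M$ is acyclic, it is contractible, and $A\subset T_A(M)$ is a quasi-isomorphism.

\begin{prop}\label{prop. zero torsion}
A quasi-isomorphism of presentations with torsion zero is simple.
\end{prop}

\begin{proof}
By Construction~\ref{construction. cylinder} and Lemma~\ref{lemma. torsion of algebras}, we may replace the map by the inclusion into its mapping cylinder. So let $i:A\subset B$ be an extension that is a quasi-isomorphism, with $\tau(i)=0$ and new generators $y_1,\dots,y_n$.

Since $i$ is a trivial cofibration, it has a retraction $r:B\to A$, and $ir$ is homotopic to $\id_B$. After substituting $y-r(y)$ for each new generator $y$, we may assume $r(y)=0$. Then every monomial of $dy$ contains a new generator. Put $M=r_*\Omega_{B/A}$. Its basis is indexed by the $y$, and its differential consists of the monomials of $dy$ that contain exactly one new generator. We have $[M]=r_*\tau(i)=0$. Hence $[M[1]]=0$, and therefore
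\begin{equation}\label{eqn. linear is trivial}
T_A(M[1])\sim_AA.
\end{equation}

Next we cone off $B$. Let $C$ be the extension of $B$ with new generators $\bar y$ and
\[
d\bar y=y-h(dy),
\]
where $h:B\to C$ is the $(\id,ir)$-derivation that vanishes on $A$ and has $h(y)=\bar y$. As in Construction~\ref{construction. cylinder}, we have $d^2=0$, and we may substitute $d\bar y$ for $y$ in the order $y_1,\bar y_1,y_2,\bar y_2,\dots$. This gives
\begin{equation}\label{eqn. cone is trivial}
C\sim_AA.
\end{equation}

We compute the pushout $r_*C$. Since $ir$ kills the $y$, for $a_0,\dots,a_l\in A$ we have
\[
h(a_0y_{j_1}a_1\cdots y_{j_l}a_l)=\pm\,a_0y_{j_1}a_1\cdots y_{j_{l-1}}a_{l-1}\,\bar y_{j_l}a_l .
\]
Applying $r$ to the coefficients kills this term unless $l=1$. So $r_*C=T_A(M[1])$, and $(ir)_*C=B\sqcup_AT_A(M[1])$. Now
\[
B\ \sim_B\ B\sqcup_AT_A(M[1])\ =\ (ir)_*C\ \sim_B\ C\ \sim_A\ A.
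\]
The first relation is the pushout of~\eqref{eqn. linear is trivial}. The second is Lemma~\ref{lemma. homotopic attaching}, applied to $B\subset C$ and the homotopic maps $ir$ and $\id_B$. The third is~\eqref{eqn. cone is trivial}. Hence $i$ is simple.
\end{proof}

\section{Isomorphisms}

The goal of this section is the following.

\begin{theorem}\label{theorem. isomorphisms}
Let $B$ be a presentation. Every isomorphism between based $B^e$-modules has torsion zero. In particular, every isomorphism of dg algebras between presentations has torsion zero.
\end{theorem}

We will construct a preferred class of based resolutions of a module without reference to any basis. The two tensor factors of $B^e$ are treated one after the other.

\subsection{Simple structures}

\begin{defn}
A {\em simple structure} on a dg $R$-module $M$ is an equivalence class of quasi-isomorphisms $P\to M$ from based modules. Two are equivalent if the resulting homotopy equivalence $P\to P'$ has torsion zero. On an acyclic module, the class of $P=0$ is called {\em trivial}.
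\end{defn}

If $M$ has simple structures, they form a torsor under $\sW(R)$, which acts by adding acyclic summands. Simple structures can be shifted, transported along quasi-isomorphisms, and pushed forward along $R\to B\otimes R$.

\begin{construction}[Assembly]\label{construction. assembly}
Let $0\to M'\to M\to M''\to0$ be exact, and let $P'\to M'$ and $P''\to M''$ represent simple structures $s'$ and $s''$. The horseshoe lemma gives a based module $P$, with based submodule $P'$ and quotient $P''$, and a compatible quasi-isomorphism $P\to M$. Write $s'*s''$ for its class.

The arrow $P'\subset P$ is cofibrant in the projective model structure on arrows. So any two choices are related by a map of pairs that commutes up to homotopy with the maps to $M'\subset M$. By Lemma~\ref{lemma. rules}(d), $s'*s''$ is well defined and is $\sW(R)$-equivariant in each variable. It is natural for quasi-isomorphisms of short exact sequences. The horseshoe lemma for a three-step filtration shows that $*$ is associative, and for a split sequence it is the direct sum.
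\end{construction}

\begin{remark}\label{remark. two filtrations}
Suppose $M$ has two finite filtrations, and their common subquotients carry simple structures. Then assembling first along either filtration gives the same result. Indeed, the two procedures correspond to two total orders on the subquotients that refine the product order. These differ by exchanges of adjacent incomparable terms, and two such terms form a direct sum.

We also note that if an isomorphism $M\to N$ preserves simple structures, then the structure assembled on its cone is trivial, by Lemma~\ref{lemma. rules}(b).
\end{remark}

\begin{defn}
A {\em lattice} is a dg $R$-module whose underlying graded module is free of finite rank. We call $R$ {\em rigid} if one can assign a simple structure $\can(M)$ to each lattice so that
\begin{enumerate}[(i)]
\item $\can$ is preserved by isomorphisms and shifts;
\item $\can(M)=\can(M')*\can(M'')$ for every short exact sequence of lattices;
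\item $\can(R)$ is given by the basis $1$.
\end{enumerate}
\end{defn}

Over a rigid $R$, the structure $\can$ on a based module is the one given by its basis. So every isomorphism of based modules has torsion zero. The field $\kk$ is rigid, because $\sW(\kk)=0$.

\begin{lemma}\label{lemma. quotients}
Let $R$ be rigid, let $N\subset N'$ be lattices, and put $G=N'/N$. There is a unique structure $\can(G)$ with $\can(N)*\can(G)=\can(N')$. It depends only on $G$, and is compatible with isomorphisms, shifts and direct sums.
\end{lemma}

\begin{proof}
The module $G$ is quasi-isomorphic to the cone of a map of based modules, so it has simple structures. Existence and uniqueness follow from equivariance. Suppose that also $G\cong N_1'/N_1$, and let $s$ and $s_1$ be the two structures on $G$. The fiber product $N''=N'\times_GN_1'$ is an extension of $N'$ by $N_1$, and also of $N_1'$ by $N$. It is therefore a lattice, and
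\[
(\can(N)\oplus\can(N_1))*s=\can(N'')=(\can(N)\oplus\can(N_1))*s_1.
\]
So $s=s_1$. The compatibilities follow.
\end{proof}

\subsection{Good filtrations}

Fix presentations $B$ and $\Lambda$, put $R=B\otimes\Lambda$, and fix an $R$-lattice $M$. The letters $x,y$ range over the generators of $B$. Choose positive integer {\em weights} $\ell(x)$ so that every monomial of $dx$ has total weight less than $\ell(x)$. An admissible order makes this possible. Let $B_{\le w}$ be the span of the monomials of weight at most $w$. It is a finite-dimensional subcomplex.

\begin{recollection}\label{recollection. fir}
Over a free algebra over a field, submodules of free modules are free~\cite{cohn}. For a graded submodule, the usual construction of a basis from leading monomials produces a homogeneous basis. It follows that the kernel of a map from a finitely generated free graded module to a finitely presented one is finitely generated and free.
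\end{recollection}

A {\em filtration} of $M$ is an increasing exhaustive sequence $F=(F_w)_{w\in\ZZ}$ of finitely generated graded $\Lambda$-submodules, zero for $w\ll0$, such that $xF_w\subset F_{w+\ell(x)}$. It is {\em closed} if $dF_w\subset F_w$. In that case each $F_w$ is a $\Lambda$-lattice. Write $F(c)_w=F_{w+c}$.

If $Q$ is a filtration, or a subquotient of one, it has operators $x:Q_w\to Q_{w+\ell(x)}$. They commute with the operator $t:Q_w\to Q_{w+1}$ induced by inclusion. We obtain maps
\[
\mu_Q:\bigoplus_xQ_{w-\ell(x)}\to Q_w,\qquad (m_x)\mapsto\sum_x x\,m_x,
\]
where we suppress the shift by the degree of $x$.

\begin{defn}
A filtration $F$ is {\em good} if, for $w\gg0$, the map $\mu_F$ is injective and $t$ induces an isomorphism $(\coker\mu_F)_w\to(\coker\mu_F)_{w+1}$.
\end{defn}

\begin{lemma}\label{lemma. good}
Let $F$ and $F'$ be good filtrations.
\begin{enumerate}[(a)]
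\item $F\subset F'(c)$ for some $c$.
\item If $F\subset F'$ and $Q=F'/F$, then $t$ is nilpotent on $Q$, and $\mu_Q$ is bijective for $w\gg0$.
\item Let $Q$ be as in (b), and let $E$ be a good filtration. Let $\phi:E_w\to Q_w$ be homogeneous maps that commute with $t$, and with $\Lambda$ and the $x$ up to the Koszul sign. Then $\ker\phi$ is a good filtration.
\item $M$ has a good closed filtration.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) There is a $w_0$ such that $F_w=F_{w-1}+\sum_xxF_{w-\ell(x)}$ for all $w>w_0$. By finite generation, choose $c$ with $F_w\subset F'_{w+c}$ for $w\le w_0$. Now use induction on $w$.

(b) By (a) we have $F\subset F'\subset F(c)\subset F'(c)$ for some $c$, so $t^c=0$ on $Q$. For $w\gg0$, the inclusions $F\subset F(c)$ and $F'\subset F'(c)$ induce isomorphisms on $\coker\mu$. Hence so does $F\subset F'$. The snake lemma shows that $\mu_Q$ is bijective.

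(c) The kernel is exhaustive because $t$ is nilpotent on $Q$. Its terms are finitely generated by Recollection~\ref{recollection. fir}. Let $I\subset Q$ be the image of $\phi$, and let $w\gg0$. The map $\mu_I$ is injective by (b). Its cokernel is a quotient of $\coker\mu_E$, so $t$ acts on it surjectively. Since $t$ is also nilpotent there, this cokernel vanishes for $w\gg0$. By the snake lemma, $\mu_{\ker\phi}$ is injective and has the same cokernel as $\mu_E$.

(d) Choose a graded $R$-basis of $M$, and let $E_w$ be its span over $B_{\le w}\otimes\Lambda$. Then $E$ is good, and $dE_w\subset E_{w+c}$ for some $c\ge0$. By the Leibniz rule, the map $d:E\to E(c)/E$ satisfies the hypotheses of (c). Its kernel $\{m\in E_w:dm\in E_w\}$ is closed.
\end{proof}

\subsection{Rigidity}

We keep the notation of the last subsection, and assume that $\Lambda$ is rigid. There is an exact sequence
\[
0\to\Omega_B\otimes_BM\to B\otimes M\to M\to0,
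\]
so the cone $P(M)$ of the first map is quasi-isomorphic to $M$. For a closed filtration $F$, put
\[
P_w(F)=(B\otimes F_w)\ \oplus\ \bigoplus_x\big(B\,\delta x\otimes F_{w-\ell(x)}\big)[1]\ \subset\ P(M).
\]
Apart from the differentials of $B$ and $M$, the differential of $b\,\delta x\otimes m$ has the following terms, up to sign:
\begin{equation}\label{eqn. three terms}
bx\otimes m,\qquad b\otimes xm,\qquad bb'\,\delta y\otimes b''m.
\end{equation}
There is one term of the last kind for each occurrence $b'yb''$ of a generator $y$ in a monomial of $dx$. By the choice of weights,
\begin{equation}\label{eqn. drop}
m\in F_{w-\ell(x)}\quad\Longrightarrow\quad b''m\in F_{w-\ell(y)-1}.
\end{equation}
So $P_w(F)$ is a dg submodule, and the union of the $P_w(F)$ is $P(M)$.

The displayed summands, taken in an admissible order, are the subquotients of a finite filtration of $P_w(F)$. Each is a shift of $B\otimes N$ for a $\Lambda$-lattice $N$. We give $P_w(F)$ the simple structure assembled from the structures $B\otimes\can(N)$.

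\begin{lemma}\label{lemma. one step}
Let $F\subset F'\subset F(1)$ be closed filtrations, and put $G=F'/F$. Suppose that $\mu_G:\bigoplus_xG_{w-\ell(x)}\to G_w$ is bijective for a given $w$. Then $P_w(F)\subset P_w(F')$ is a quasi-isomorphism that preserves simple structures.
\end{lemma}

\begin{proof}
We have $F'_{v-1}\subset F_v$ for all $v$. So the first kind of term in~\eqref{eqn. three terms} vanishes in the quotient $P_w(F')/P_w(F)$. By~\eqref{eqn. drop}, so does the third. For the same reason $dx$ acts by zero from $G_{w-\ell(x)}$ to $G_w$, so that $\mu_G$ is a chain map. Hence
\[
P_w(F')/P_w(F)=B\otimes\cone(-\mu_G),
\]
which is acyclic.

Give each $G_v$ the structure of Lemma~\ref{lemma. quotients}. By Remark~\ref{remark. two filtrations}, the structure on $P_w(F')$ is assembled from that on $P_w(F)$ and the structure that the $G_v$ induce on the quotient. The isomorphism $-\mu_G$ preserves the structures of Lemma~\ref{lemma. quotients}. So the structure on the quotient is trivial, which proves the claim.
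\end{proof}

\begin{prop}\label{prop. rigid}
If $B$ and $\Lambda$ are presentations and $\Lambda$ is rigid, then $B\otimes\Lambda$ is rigid.
\end{prop}

\begin{proof}
Let $M$ be a lattice, and choose a good closed filtration $F$. Apply Lemmas~\ref{lemma. good}(b) and~\ref{lemma. one step} to $F\subset F(1)$. They show that, for $w\gg0$, the inclusions $P_w(F)\subset P_{w+1}(F)$ are quasi-isomorphisms that preserve simple structures. So $P_w(F)\to M$ is a quasi-isomorphism for $w\gg0$, and it defines a structure $\can(M)$ that does not depend on $w$.

Let $F'$ be another good closed filtration. After reindexing, we have $F\subset F'\subset F(c)$ by Lemma~\ref{lemma. good}(a). For $0\le j\le c$ put
\[
F^j=F'\cap F(j)=\ker\big(F'\to F(c)/F(j)\big).
\]
These filtrations are closed, and they are good by Lemma~\ref{lemma. good}(c). We have $F^0=F$, $F^c=F'$ and $F^j\subset F^{j+1}\subset F^j(1)$. By Lemmas~\ref{lemma. good}(b) and~\ref{lemma. one step}, they all define the same structure. Thus $\can(M)$ does not depend on $F$, and property (i) follows.

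For (ii), let $0\to M'\to M\to M''\to0$ be an exact sequence of lattices. Split it as a sequence of graded modules, and let $\theta:M''\to M'$ be the off-diagonal part of the differential. Choose good closed filtrations $F'$ and $F''$ of $M'$ and $M''$. The argument for Lemma~\ref{lemma. good}(a) gives a $c$ with $\theta F''\subset F'(c)$. Then $F=F'(c)\oplus F''$ is a good closed filtration of $M$, and
\[
0\to P_w(F'(c))\to P_w(F)\to P_w(F'')\to0
\]
is exact. The structure on the middle term is assembled from the outer ones, by property (ii) for $\Lambda$ and Remark~\ref{remark. two filtrations}.

For (iii), take $M=B\otimes\Lambda$ and $F_w=B_{\le w}\otimes\Lambda$. Then $P_0(F)=B\otimes\Lambda$, with its standard basis. Since $B$ is free, Lemma~\ref{lemma. one step} applies to $F\subset F(1)$ for every $w\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem. isomorphisms}]
Proposition~\ref{prop. rigid} with $\Lambda=\kk$ shows that every presentation is rigid. A second application, with $\Lambda=B^{\op}$, shows that $B^e$ is rigid. This gives the first claim. If $f:A\to B$ is an isomorphism of dg algebras, then $f_*\Omega_A\to\Omega_B$ is an isomorphism of based $B^e$-modules.
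\end{proof}

\subsection{Proofs of Theorems~\ref{theorem. main} and~\ref{theorem. classification}}

\begin{proof}[Proof of Theorem~\ref{theorem. main}]
Proposition~\ref{prop. zero torsion} shows that (a) implies (b).

Each move, and the homotopy inverse of each move, is a stable tame isomorphism. Stable tame isomorphisms are closed under composition up to homotopy. Indeed, write stabilizations as free products. Tame isomorphisms $A\sqcup S_1\cong B\sqcup S_2$ and $B\sqcup S_3\cong C\sqcup S_4$ then give a tame isomorphism $A\sqcup S_1\sqcup S_3\cong C\sqcup S_4\sqcup S_2$. So (b) implies (c).

Clearly (c) implies (d). Finally, (d) implies (a) by Theorem~\ref{theorem. isomorphisms} and Lemma~\ref{lemma. torsion of algebras}.
\end{proof}

Corollary~\ref{cor. tame} is the implication from (d) to (c).

\begin{proof}[Proof of Theorem~\ref{theorem. classification}]
By Lemma~\ref{lemma. torsion of algebras}, the formula for the action is well defined and $\tau(\alpha f)=\alpha\cdot\tau(f)$. So the torsions of the quasi-isomorphisms $B\to A$ form a single orbit. By Theorem~\ref{theorem. main}, this orbit depends only on the stable tame class of $B$.

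Suppose $B$ and $B'$ give the same orbit. Choose $f:B\to A$ and $f':B'\to A$ with equal torsion, and choose $g:B\to B'$ with $f'g$ homotopic to $f$. Then $f'_*\tau(g)=0$, so $\tau(g)=0$ by Proposition~\ref{prop. K theory}. Hence $B$ and $B'$ are stably tame isomorphic.

For surjectivity, let $M$ be an acyclic based $A^e$-module, with inclusion $i:A\to T_A(M)$ and projection $r:T_A(M)\to A$. Then $0=\tau(ri)=\tau(r)+[M]$. So every element of $\Wh(A)$ occurs.
\end{proof}

\section{Computations}\label{section. corollaries}

\subsection{Proof of Corollary~\ref{cor. nothing lost}}

\begin{proof}
(a) The groups $K_0$ and $K_1$ of a connective dg algebra agree with those of its $H^0$. So $K_i(A^e)=K_i(\kk)$ for $i=0,1$, and $\Wh(A)=0$ by~\eqref{eqn. Wh sequence}.

(b) Any two acyclic presentations are quasi-isomorphic. Their $K$-groups vanish, so $\Wh=\ZZ$, and the torsion of a quasi-isomorphism is the difference of the Euler characteristics.
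\end{proof}

\subsection{Reidemeister torsion}

\begin{construction}\label{construction. rho}
Let $A$ be a presentation with $H^i(A)=0$ for $i>0$. There is a map $\alpha:A\to H^0(A)$ that induces the identity on $H^0$, and it is unique up to homotopy. Let $\theta:H^0(A)^e\to K$ be a $\kk$-algebra map to a field, and suppose that $\theta_*\alpha_*D_A$ is acyclic. Its class
\[
\rho(A,\theta)\in\sW(K)=K^\times/\kk^\times
\]
is the usual alternating product of determinants. (The complex is a version of the bilinearized complex of~\cite{bourgeois-chantraine}.)

For a quasi-isomorphism $f:A\to B$, the map $f_*D_A\to D_B$ has torsion $-\tau(f)$. Hence
\begin{equation}\label{eqn. rho}
\rho(B,\theta)\big/\rho(A,\theta\circ f)\quad\text{is the image of $-\tau(f)$ in $\sW(K)$.}
\end{equation}
Applying this to the two inclusions $A\to\Cyl(\id_A)$ shows that $\rho$ does not depend on $\alpha$. By Theorem~\ref{theorem. main}, stable isomorphisms preserve $\rho$.
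\end{construction}

\subsection{Proof of Corollary~\ref{cor. laurent}}

\begin{proof}
The subalgebra $A_0$ generated by $t,s,a,b,c$ is Kontsevich's model for the derived localization of $\kk[t]$ at $t$; see~\cite[\S3.7]{drinfeld}. It is therefore quasi-isomorphic to $\kk[t^{\pm1}]$. The algebra $A_{m,n}$ is the tensor algebra over $A_0$ of an acyclic based bimodule, so it is also quasi-isomorphic to $\kk[t^{\pm1}]$.

Put $\xi=t\otimes1$ and $\eta=1\otimes t$, and let $\theta$ be the inclusion into $K=\kk(\xi,\eta)$. Up to signs, the differential of $\theta_*\alpha_*D_{A_{m,n}}$ is
\begin{gather*}
\delta t\mapsto\xi-\eta,\qquad \delta s\mapsto\xi^{-1}-\eta^{-1},\qquad
\delta a\mapsto\eta^{-1}\delta t+\xi\,\delta s,\qquad \delta b\mapsto\xi^{-1}\delta t+\eta\,\delta s,\\
\delta c\mapsto\eta\,\delta a-\xi\,\delta b,\qquad \delta p\mapsto0,\qquad \delta q\mapsto\xi^m\eta^n\,\delta p.
\end{gather*}
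Pair $\delta t$ with $1$, $\delta a$ with $\delta s$, $\delta c$ with $\delta b$, and $\delta q$ with $\delta p$. This gives
\[
\rho(A_{m,n},\theta)=(\xi-\eta)\cdot\xi^{-1}\cdot\xi\cdot\xi^m\eta^n=(\xi-\eta)\,\xi^m\eta^n.
\]

By the Bass--Heller--Swan theorem, $\Wh(A_0)=K_1(\kk[\xi^{\pm1},\eta^{\pm1}])/\kk^\times$ is the group of monomials $\xi^m\eta^n$. It injects into $K^\times/\kk^\times$. Let $B$ be any presentation quasi-isomorphic to $\kk[t^{\pm1}]$, and identify $H^0(B)$ with $\kk[t^{\pm1}]$. By~\eqref{eqn. rho}, we have $\rho(B,\theta)=\rho(A_{m,n},\theta)$ for exactly one pair $(m,n)$. For that pair, the quasi-isomorphism $A_{m,n}\to B$ compatible with the identification has torsion zero.

The identification can be changed by the automorphisms $t\mapsto ut^{\pm1}$. Modulo scalars, the only effect is to exchange $(\xi-\eta)\xi^m\eta^n$ with $(\xi-\eta)\xi^{-m-1}\eta^{-n-1}$. Theorem~\ref{theorem. main} now gives the result.
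\end{proof}

\subsection{Proof of Corollary~\ref{cor. legendrian}}

\begin{recollection}\label{recollection. spheres}
For every closed oriented $3$-manifold $L$, there is a Legendrian sphere $\Lambda_L\subset\RR^5$ whose Chekanov--Eliashberg algebra over $\ZZ$ is quasi-isomorphic to the chains $C_{-*}(\Omega L;\ZZ)$ on the based loop space. This combines the following known results.
\begin{enumerate}[(i)]
\item The complement of an open ball in $L$ embeds in the standard $6$-ball as a flexible Lagrangian with Legendrian boundary $\Lambda_L$~\cite{egl}. Attaching a Weinstein handle along $\Lambda_L$ gives a domain that is obtained from the disk bundle of $T^*L$ by adding a flexible cobordism. The cocore of the handle is a cotangent fiber of $L$.
\item Viterbo restriction to $T^*L$ is the quotient by the cocores of that cobordism~\cite{gps}. These are zero objects, since their attaching spheres are loose.
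\item The wrapped Floer algebra of a cotangent fiber is $C_{-*}(\Omega L;\ZZ)$~\cite{abouzaid}.
\item The wrapped Floer algebra of the cocore is quasi-isomorphic to the Chekanov--Eliashberg algebra of the attaching sphere, which may be computed in a Darboux chart containing that sphere~\cite{bee,ekholm,ekholm-lekili}. The surgery map is triangular for the action filtration, with diagonal entries $\pm1$, and we use it with integer coefficients.
\end{enumerate}
\end{recollection}

\begin{proof}[Proof of Corollary~\ref{cor. legendrian}]
For $q=1,2$ let $L_q$ be the lens space $L(5,q)$, with fundamental group $\pi=\ZZ/5=\langle g\rangle$. Let $A_q$ be the integral Chekanov--Eliashberg algebra of $\Lambda_{L_q}$. It is a presentation over $\ZZ$, with $H^0(A_q)=\ZZ[\pi]$.

The group $\pi$ acts trivially on $\pi_3(L_q)$. So the cohomology algebra of $A_q\otimes\QQ$ is $\QQ[\pi][u]$, with $u$ central of degree $-2$. Since $\QQ[\pi]$ is separable, this algebra has projective dimension one as a bimodule. Kadeishvili's obstructions to formality lie in Hochschild cohomology of degree at least three~\cite{kadeishvili}, so they vanish. Hence $A_1\otimes\QQ$ and $A_2\otimes\QQ$ are both formal, and they are quasi-isomorphic.

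Let $\zeta$ be a primitive fifth root of unity. Let $\theta:\QQ[\pi]^e\to\QQ(\zeta)$ send $g\otimes1$ to $\zeta$ and $1\otimes g$ to $1$. We compute $\rho_q=\rho(A_q\otimes\QQ,\theta)$ from the integral structure. The based complex
\[
\ZZ[\pi]\otimes_{A_q}D_{A_q}\otimes_{A_q}\ZZ\ \simeq\ \ZZ[\pi]\otimes^{\mathbb L}_{C_{-*}(\Omega L_q)}\ZZ
\]
is homotopy equivalent over $\ZZ[\pi]$ to the cellular chain complex of the universal cover of $L_q$. The latter has Reidemeister torsion $(\zeta-1)(\zeta^r-1)$, where $qr\equiv1\bmod5$~\cite{milnor}. The determinant of the torsion of the homotopy equivalence is a unit of $\ZZ[\pi]$. Such a unit has augmentation $\pm1$, so its image in $\ZZ[\zeta]$ is congruent to $\pm1$ modulo $\zeta-1$. Therefore $\rho_q$ is represented by $(\zeta-1)^2w_q$, where $w_q\in\ZZ[\zeta]^\times$ and
\[
w_1\equiv\pm1,\qquad w_2\equiv\pm3\pmod{\zeta-1}.
\]

Suppose that $A_1\otimes\QQ$ and $A_2\otimes\QQ$ were stably isomorphic. The induced automorphism of $\QQ[\pi]=\QQ\times\QQ(\zeta)$ is the identity on the first factor, and is some $\sigma:\zeta\mapsto\zeta^a$ on the second. By Construction~\ref{construction. rho},
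\[
(\zeta-1)^2w_2=c\,(\zeta^a-1)^2\,\sigma(w_1)\qquad\text{for some }c\in\QQ^\times.
\]
Since $(\zeta^a-1)/(\zeta-1)$ is a unit of $\ZZ[\zeta]$, so is $c$, and hence $c=\pm1$. Dividing by $(\zeta-1)^2$ and reducing modulo $\zeta-1$ gives $3\equiv\pm a^2\bmod5$. This is impossible, because $\pm a^2\equiv\pm1\bmod 5$.
\end{proof}

\end{document}
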